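\documentclass[]{article}

\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false, pdfborder={0 0 0}]{hyperref}

\title{Integrable measure equivalence and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fol}{\operatorname{F\text{\o}l}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}

\begin{document}
\maketitle

\begin{abstract}
We determine the finitely generated groups that are $L^1$ measure equivalent to the free group $F_2$. They are the accessible groups with infinitely many ends whose one-ended factors satisfy $\sum_n n^{-2}\log\Fol(n)<\infty$. For each of them we compute the supremum of the exponents $p$ for which it is $L^p$ measure equivalent to $F_2$. For $\Z^2*\Z$ this number is $(3+\sqrt5)/2$. Contrary to a published statement, free groups are not rigid under integrable orbit equivalence: for every $p<\infty$, the group $F_2$ is $L^p$ orbit equivalent to a non-hyperbolic group. Exponential integrability restores rigidity, and rigidity under all finite moments is equivalent to a weak form of Grigorchuk's gap conjecture.
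\end{abstract}

\tableofcontents

\section{Introduction}

Two countable groups are measure equivalent (ME) if they have commuting, free, measure preserving actions on a standard measure space, each with a fundamental domain of finite measure. A long-standing problem is to describe the groups that are ME to the free group $F_2$. This class contains the hyperbolic surface groups and all non-trivial free products of infinite amenable groups \cite{Gab05}, and it has no known algebraic description.

Quantitative measure equivalence \cite{BFS,DKLMT} refines this relation by asking that the associated cocycles be integrable. Delabie, Koivisto and Tessera \cite{DKT} used maps between sofic approximations to build exponentially integrable couplings between solvable groups that are not quasi-isometric, and asked whether non-amenable Baumslag--Solitar groups behave in the same way. Among non-amenable groups the first case to understand is $F_2$, for which there are two questions:
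\begin{itemize}
\item which groups admit an integrable coupling with $F_2$?
\item for those that do, how integrable can the coupling be?
\end{itemize}
We answer the first question completely, and we find the critical exponent in the second.

\subsection{Quantitative measure equivalence and splittings}

All groups are finitely generated. A coupling from $\Lambda$ to $\Gamma$, with fundamental domains $X_\Lambda$ and $X_\Gamma$, has two cocycles $\alpha\colon\Lambda\times X_\Gamma\to\Gamma$ and $\beta\colon\Gamma\times X_\Lambda\to\Lambda$. It is an \emph{$(L^p,L^q)$ coupling} if $|\alpha(s,\cdot)|\in L^p$ and $|\beta(a,\cdot)|\in L^q$ for all generators $s$ and $a$. We write $\exp$ in place of $L^p$ or $L^q$ when some exponential moment is finite. The groups are \emph{$L^p$ ME} if they have an $(L^p,L^p)$ coupling. The coupling is an \emph{orbit equivalence} (OE) coupling if $X_\Lambda=X_\Gamma$. In general we assume no relation between the two domains.

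A group is \emph{accessible} if it acts minimally and without inversions on a tree, with finite edge stabilizers and with finite or one-ended vertex stabilizers. The one-ended vertex stabilizers are its \emph{one-ended factors}. There are finitely many up to conjugacy. Inaccessible groups exist \cite{Dun}.

For a group with finite symmetric generating set $S$, put $\delta A=\{(g,s)\in A\times S\mid gs\notin A\}$. The F\o lner function $\Fol(n)$ is the least size of a non-empty finite set with $|A|\geq n|\delta A|$. We shall use the condition
\[
(\mathrm F_p)\qquad\qquad \sum_{n\geq1}\frac{(\log\Fol(n))^p}{n^2}<\infty .
\]
Groups of polynomial growth satisfy it for all $p$, and $(\mathrm F_1)$ forces subexponential growth.

\subsection{Motivation: are free groups rigid?}

Bader, Furman and Sauer \cite{BFS} proved that lattices in real hyperbolic spaces, including surface groups, are rigid under $L^1$ ME. For free groups, the main theorem of Bowen's paper \cite{Bow} states that an accessible group which is $L^1$ OE to a free group is virtually free. This statement turns out to be incorrect.

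\begin{theorem}\label{thm:OE}
For every $d\geq2$ there is an OE coupling from $\Z^d*\Z$ to $F_2$ which is $(\exp,L^q)$ for all $q<d$.
\end{theorem}

The coupling is explicit, and \S\ref{sec:OE} can be checked by hand independently of the rest of the paper. No result of \cite{Bow} is used below. The mechanism is that a F\o lner set of diameter $r$ can be spanned by a tree of depth $O(\log r)$ with very few long edges.

\subsection{Main results}

Our first result describes the $L^1$ ME class of $F_2$. Accessibility is part of the conclusion.

\begin{theorem}\label{thm:L1}
For a finitely generated group $\Lambda$, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is $L^1$ ME to $F_2$.
\item For every $q<\infty$ there is an $(L^1,L^q)$ coupling from $\Lambda$ to $F_2$.
\item $\Lambda$ is accessible, has infinitely many ends, and its one-ended factors satisfy $(\mathrm F_1)$.
\end{enumerate}
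\end{theorem}

Thus Bowen's conclusion does hold, even for ME and without assuming accessibility, when $\Lambda$ has no one-ended subgroup of subexponential growth. For linear groups, the Tits alternative and the Milnor--Wolf theorem show that the last condition in (3) means that the one-ended factors are virtually nilpotent.

We now turn to higher moments.

\begin{theorem}\label{thm:Lp}
Let $\Lambda$ be accessible with infinitely many ends, and let $1\leq p,q<\infty$.
\begin{enumerate}
\item Assume that each one-ended factor either has polynomial growth of degree $d$ with
\[(p-1)(q-d)<d-1,\]
or has superpolynomial growth and satisfies $(\mathrm F_p)$. Then there is an $(L^p,L^q)$ coupling from $\Lambda$ to $F_2$.
\item Assume that such a coupling exists. Then each one-ended factor satisfies $(\mathrm F_{p'})$ for all $0<p'<p$, and each factor of polynomial growth of degree $d$ satisfies $(p-1)(q-d)\leq d-1$.
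\end{enumerate}
\end{theorem}

For a one-ended group $P$, define
\[
p(P)=\begin{cases}
\dfrac{d+1+\sqrt{(d+1)^2-4}}{2}&\text{if $P$ has polynomial growth of degree $d$,}\\[2ex]
\displaystyle\liminf_{n\to\infty}\frac{\log n}{\log\log\Fol(n)}&\text{otherwise.}
\end{cases}
\]

\begin{corollary}\label{cor:exponent}
If $\Lambda$ is $L^1$ ME to $F_2$, then the supremum of the $p$ for which $\Lambda$ is $L^p$ ME to $F_2$ is the minimum of $p(P)$ over its one-ended factors, and is $\infty$ if there are none.
\end{corollary}

We do not decide whether this supremum is attained when it is finite and larger than $1$.

\subsection{An application}

In \cite{DKLMThyp} it is shown that a cobounded $(L^p,L^\infty)$ coupling from a hyperbolic group to a non-hyperbolic one forces $p$ to be less than a constant depending only on the hyperbolic group. By Theorem \ref{thm:OE}, this fails for $F_2$ as soon as $L^\infty$ is weakened to $\exp$. No finite $p$ guarantees that a group $L^p$ OE to $F_2$ is hyperbolic. The next theorem says what happens beyond finite $p$. We write $V(r)$ for the size of a ball of radius $r$.

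\begin{theorem}\label{thm:gap}
\begin{enumerate}
\item If there is an $(L^p,\exp)$ coupling from $\Lambda$ to $F_2$ with $p>4$, then $\Lambda$ is virtually free. In particular this holds for $(\exp,\exp)$ couplings.
\item The following two statements are equivalent.
\begin{enumerate}
\item Every group that is $L^p$ ME to $F_2$ for all $p<\infty$ is virtually free.
\item Every group with $\log V(r)\leq r^{o(1)}$ has polynomial growth.
\end{enumerate}
\end{enumerate}
\end{theorem}

The first item contrasts with the solvable groups of \cite{DKT}. Statement (b) is a weak form of Grigorchuk's gap conjecture \cite{Gri}, on which we make no progress. We also know of no group of superpolynomial growth satisfying $(\mathrm F_1)$. If there is none, then Theorem \ref{thm:L1} involves only virtually nilpotent factors.

\subsection{Organisation}

In \S\ref{sec:prelim} we translate couplings into invariant random trees. Couplings are built in \S\ref{sec:construction}, with random partitions of the kind introduced in \cite{CKR,KT}. Lemma \ref{lem:fat} is a variant of the expander decompositions of \cite{GRST}. In \S\ref{sec:access} we prove accessibility by a dimension count in the spirit of Linnell \cite{Lin}. In \S\ref{sec:constraints} we constrain the one-ended factors. The starting point there, that a one-ended subgroup selects an end of the tree, is due to Bowen \cite{Bow}. The estimates are related to the isoperimetric obstruction of \cite{DKLMT} and to the lower bound on average stretch of \cite{AKPW}. The main theorems are assembled in \S\ref{sec:proofs}, and Theorem \ref{thm:gap} is proved in \S\ref{sec:gap}.

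\section{Preliminaries}\label{sec:prelim}

Cayley graphs have edges $(g,gs)$, and groups act on them on the left. Constants $c,C>0$ may change from line to line.

All random objects are defined over a probability measure preserving action and are equivariant. Arbitrary finite choices are made uniformly and independently, which amounts to passing to an extension of the action. We use the \emph{mass transport principle}: if $m(g,h)\geq0$ is equivariant, then $\E\sum_h m(1,h)=\E\sum_g m(g,1)$.

\subsection{Isoperimetry}

Let $j(m)=\max\{|A|/|\delta A| : 0<|A|\leq m\}$. We use three standard facts.
\begin{enumerate}
\item[(I1)] $j(m)\leq Cr$ whenever $2m\leq V(r)$ \cite{CSC}.
\item[(I2)] A one-ended group satisfies either $V(r)\asymp r^d$ for an integer $d\geq2$, or $V(r)/r^Q\to\infty$ for every $Q$ \cite{Gro,DW}. In the second case (I1) gives $|\delta A|\geq c_Q|A|^{1-1/Q}$ for every $Q$ and every finite $A$.
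\item[(I3)] For any integer $b\geq2$, condition $(\mathrm F_p)$ is equivalent to $\sum_k 2^{kp}/j(b^{2^k})<\infty$.
\end{enumerate}
For (I3), write $1/j=\int_j^\infty t^{-2}dt$ and note that $j(m)<t$ if and only if $m<\Fol(t)$.

\begin{lemma}\label{lem:iso}
Let $f\geq0$ be a random function on an infinite group $P$, and let $\sim$ be a random partition of $P$ into sets of size at most $m$. Put $\partial_s=\max\{0,\,f(1)-f(s)\mathbf 1_{1\sim s}\}$. Then
\[\E f(1)\leq j(m)\sum_{s\in S}\E\,\partial_s.\]
\end{lemma}

\begin{proof}
If $f'\geq0$ is supported on at most $m$ points, the definition of $j$ applied to its level sets gives $\sum_g f'(g)\leq j(m)\sum_{g,s}\max\{0,f'(g)-f'(gs)\}$. Apply this to the restriction of $f$ to each class, and use mass transport inside the classes.
\end{proof}

\subsection{Tree models}

\begin{definition}
A \emph{tree model} of $\Lambda$ is a random tree $T$ of uniformly bounded degree, with maps $\iota\colon\Lambda\to T$ and $\pi\colon T\to\Lambda$ on vertices, such that $\E|\pi^{-1}(1)|<\infty$. We call $\pi(v)$ the \emph{location} of $v$. An oriented edge is located at its origin. The \emph{density} $\langle f\rangle$ of a function on vertices or oriented edges is the expected sum of $f$ over those located at $1$. Put
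\[D_s=d_T(\iota(1),\iota(s)),\qquad \ell(u,v)=d_\Lambda(\pi u,\pi v).\]
The model has \emph{type $(p,q)$} if $D_s\in L^p$ for all $s\in S$ and $\langle\ell^q\rangle<\infty$.
\end{definition}

We identify oriented edges with half-trees $H$. Mass transport gives
\begin{equation}\label{eq:capacity}
\langle|\iota^{-1}(v)|\rangle=1,\qquad \langle|\delta(\iota^{-1}H)|\rangle=\sum_{s\in S}\E D_s .
\end{equation}
Call $A\subset\Lambda$ a \emph{cut} if $\delta A$ is finite. In a model of type $(1,1)$, the fibers of $\iota$ are therefore finite and every $\iota^{-1}H$ is a cut, almost surely.

A vertex is \emph{branching} if its removal leaves at least three infinite components. A model is \emph{bushy} if every vertex is within a fixed distance of a branching vertex.

\begin{proposition}\label{prop:dictionary}
An $(L^p,L^q)$ coupling from $\Lambda$ to $F_2$ yields a $4$-regular model of type $(p,q)$, in which $D_s$ and $\ell$ are the word lengths of the two cocycles. Conversely, a bushy model of type $(p,q)$ yields an $(L^p,L^q)$ coupling from $\Lambda$ to $F_2$.
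\end{proposition}

\begin{proof}
Given a coupling $\Omega$, normalize so that $X_{F_2}$ has measure $1$, and take $\Omega/F_2$ as probability space. Let $T$ be the corresponding $F_2$-orbit with its Cayley graph structure. Let $\iota(g)$ be the unique point of $T$ in $gX_{F_2}$, and put $\pi(\omega)=g$ for $\omega\in gX_\Lambda$. Densities are then integrals over $X_\Lambda$. Moreover $D_s=|\alpha(s^{-1},\cdot)|$, and $\ell(\omega,a\omega)=|\beta(a,\omega)|$ for $\omega\in X_\Lambda$.

Conversely, start from a bushy model. Delete the vertices that lie on no bi-infinite geodesic, suppress the vertices of degree $2$, and blow up the remaining vertices into finite trivalent trees with the same location. Compose $\iota$ with a map to a nearby remaining vertex. All these moves have bounded range, so we obtain a $3$-regular model of the same type.

Give it a uniformly random proper edge colouring by three colours. Let $\Omega$ be the space of pairs (sample, vertex), with the product of $\PP$ and counting measure. The group $\Lambda$ acts diagonally, and $\Gamma=\Z/2*\Z/2*\Z/2$ acts by moving the vertex along the colours. The sets $\{\pi(v)=1\}$ and $\{v=\iota(1)\}$ are fundamental domains of finite measure, and the cocycles have lengths $D_s$ and $\ell$. Finally, restrict to the index two subgroup $F_2$ of $\Gamma$.
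\end{proof}

\subsection{Trees of spaces}\label{sec:spaces}

Let $\Lambda$ be accessible with infinitely many ends, acting on a tree $\Sc$ as in the definition. Let $v_1,\dots,v_r$ represent the vertex orbits, with stabilizers $\Lambda_1,\dots,\Lambda_r$. We define a random graph $\G$ on $\Lambda\times\{1,\dots,r\}$.

Over the vertex $gv_i$ we put the \emph{piece} $g\Lambda_i\times\{i\}$, which is a copy of a Cayley graph of $\Lambda_i$. In each edge orbit fix an edge $e$, with endpoints $v_i$ and $tv_j$. Over $ge$ we put a single \emph{bridge}, joining $(gk,i)$ to $(gkt,j)$, where $k$ is a uniformly random element of the finite stabilizer of $e$. The endpoints of bridges are called \emph{ports}.

The graph $\G$ has bounded degree and is quasi-isometric to $\Lambda=\Lambda\times\{1\}$, with deterministic constants. Every point of a piece is within a fixed distance $C_0$ of a port of that piece. Since $\Sc$ is minimal, each bridge separates $\G$ into two infinite sides.

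\section{Construction of couplings}\label{sec:construction}

\subsection{An explicit orbit equivalence}\label{sec:OE}

\begin{proof}[Proof of Theorem \ref{thm:OE}]
Let $\Lambda=\Z^d*\langle t\rangle$, and let $\Z_2$ denote the $2$-adic integers. For each coset of $\Z^d$, choose independently a Haar random $\Z^d$-equivariant map from this coset to $\Z_2^d$. The resulting action of $\Lambda$ is essentially free. Interleaving the binary digits of the $d$ coordinates attaches to each $g\in\Lambda$ a uniformly distributed sequence $\kappa(g)\in\{0,1\}^{\mathbb N}$. Almost surely, $\kappa$ maps each coset bijectively onto a class of sequences that agree from some digit on, and the zero sequence does not occur.

Let $h(g)\geq0$ be the position of the first $1$ in $\kappa(g)$. The \emph{parent} of $g$ is the point of its coset obtained by setting digit $h(g)$ to $0$ and digit $h(g)+1$ to $1$. This defines a spanning tree of each coset. Points with $h=0$ have degree $1$, and all other points have degree $3$.

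Let $\bar g$ be the point of the coset of $g$ obtained by setting digit $0$ to $1$. It is equal or adjacent to $g$. For every $g\in\Lambda$, add an edge from $\bar g$ to $gt$, and call the resulting graph $T$. Contracting the cosets gives the Bass--Serre tree of $\Lambda$, so $T$ is a tree. Every point is $gt$ for exactly one $g$, and every point with $h=0$ is $\bar g$ for exactly two. Hence $T$ is $4$-regular.

Suppose that two points of a coset both have $h<n$ and agree in all digits of rank at least $n$. Then they have the same ancestor with $h=n$, so their $T$-distance is at most $2n$. For two neighbours in $\Z^d$ this hypothesis fails with probability $O(2^{-n/d})$. Also $d_T(g,gt)\leq d_T(g,\bar g)+1$. So $d_T(1,s)$ has an exponential moment for every generator $s$.

In the other direction, the edges of $T$ at $g$ have $\Lambda$-length at most $C2^{h(g)/d}$, and $\PP(h(g)=n)=2^{-n-1}$. These lengths are therefore in $L^q$ for all $q<d$.

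Finally, choose uniformly at random a labelling that makes $T$ the Cayley graph of $F_2$. Moving the origin along $T$ defines a free action of $F_2$ with the same orbits as $\Lambda$. Its cocycles have the lengths just estimated.
\end{proof}

\subsection{From the factors to the group}

Let $P$ be a one-ended factor, identified with a piece of $\G$.

\begin{definition}
A \emph{$(p,q)$-canopy} on $P$ is a $P$-equivariant random one-ended tree $T_P$ of bounded degree. Its vertices are located in $P$ and include the ports, each located at itself. We orient $T_P$ towards its end and require the following.
\begin{enumerate}
\item Every vertex that is not a port has two children.
\item The sum of $(1+\ell)^q$ over the edges has finite density in $P$.
\item For all $y,y'\in P$, the variable $d_{T_P}(y,y')$, taken to be $0$ unless both are ports, is in $L^p$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:assembly}
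If every one-ended factor of $\Lambda$ has a $(p,q)$-canopy, then there is an $(L^p,L^q)$ coupling from $\Lambda$ to $F_2$.
\end{proposition}

\begin{proof}
In $\G$, replace each infinite piece by a canopy, independently given the ports. Replace each finite piece by a single vertex, and keep the bridges. The result $T$ is a tree, because $\Sc$ is one. Let $\iota(g)$ be a port close to $g$.

A geodesic of $\G$ from $\iota(1)$ to $\iota(s)$ consists of boundedly many bridges and passages between ports, all within bounded distance of $1$. So $D_s\in L^p$ by (3), while $\langle\ell^q\rangle<\infty$ by (2).

By (1), every vertex of a canopy has a port at or below it, and every bridge leads to an infinite part of $T$. Hence every canopy vertex that has a child is branching, and every canopy vertex is adjacent to such a vertex. As $\Sc$ is cocompact, has no leaves and is not a line, each finite piece is within bounded distance of an infinite piece or of a finite piece with three bridges. So $T$ is bushy, and Proposition \ref{prop:dictionary} applies.
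\end{proof}

\subsection{Factors of polynomial growth}

Here we trade one moment against the other by subdividing the long edges. Each subdivision point must carry a bridge, since it would otherwise disappear when the tree is made regular.

\begin{proposition}\label{prop:poly}
If $P$ has polynomial growth of degree $d\geq2$ and $(p-1)(q-d)<d-1$, then $P$ has a $(p,q)$-canopy.
\end{proposition}

\begin{proof}
The hypothesis says that $\theta+(1-\theta)q<d$ for $\theta=1/p$. Fix $\theta\in(0,1/p)$ satisfying the same inequality. We shall choose a large integer $M$, and then a large integer $k_0$. Put $\ell_k=\lceil M^{(1-\theta)k}\rceil$.

\medskip\noindent\textbf{First step: a tree of nets.}
Independently for each $k\geq k_0$, let $N_k$ be an invariant random maximal $M^k$-separated subset of $P$. Give each $z\in N_k$ an independent uniform label, and an independent radius uniform in $[M^k,2M^k]$. For $y\in P$, let $a_k(y)\in N_k$ be the point of smallest label whose ball contains $y$. Only a bounded number of these balls can contain a given point, so
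\begin{equation}\label{eq:separate}
d(y,y')\leq10M^{k-1}\quad\Longrightarrow\quad\PP(a_k(y)\neq a_k(y'))\leq C_1/M,
\end{equation}
where $C_1\geq1$ does not depend on $M$.

Create a \emph{node} $(k,z)$ for each $z\in N_k$. For $k>k_0$, join each node $(k-1,y)$ to $(k,a_k(y))$ by a new path. Its interior vertices are located along a geodesic of $P$ at spacing $\ell_k$, so it has at most $3M^{\theta k}$ edges. The nodes $(k,z)$, and the interior vertices of the paths leading to them, are the \emph{vertices of level $k$}. They have density at most $C_MM^{(\theta-d)k}$, and a ball of radius $\ell_k$ contains at most $C_M$ of them.

\medskip\noindent\textbf{Second step: moving the vertices to ports.}
We treat the levels in increasing order. Each vertex of level $k$ is moved to an unused port within distance $\ell_k$, greedily in a random order. A ball of radius $2\ell_k$ contains at most $C_M'\ell_k^d\sum_{i\geq k_0}\ell_i^{-d}$ vertices of level at most $k$, whereas a ball of radius $\ell_k$ contains at least $c\ell_k^d$ ports. So the procedure never gets stuck if $k_0$ is large. At the end, join each unused port $y$ to the node $(k_0,a_{k_0}(y))$.

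The resulting forest has bounded degree, and all its vertices are ports. Each vertex has a parent and finitely many descendants. The edges of level $k$ have length $O(\ell_k)$. Hence the density in (2) is at most $C\sum_k M^{(\theta-d+(1-\theta)q)k}<\infty$.

\medskip\noindent\textbf{Last step: distances in the tree.}
Fix $y,y'\in P$. Stop the construction after level $k$, and attach the ports unused so far to level $k_0$ as above. Let $A_k$ be the event that $y$ and $y'$ are ports lying below different nodes of level $k$. This event is independent of $a_{k+1}$. The two nodes correspond to points of $N_k$ within distance $3M^k$ of $y$ and $y'$ respectively. A given point is used at level $k+1$ with probability at most $C_MM^{-k}$, because $d-\theta\geq1$. For large $k$, (\ref{eq:separate}) therefore gives
\[\PP(A_{k+1})\leq \frac{C_1}{M}\PP(A_k)+2C_MM^{-k}.\]
It follows that $\PP(A_k)=O((2C_1/M)^k)$.

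If $A_k$ fails and neither point is used at a level above $k$, then $d_{T_P}(y,y')=O(M^{\theta k})$. So the forest is a one-ended tree, and (3) holds once $2C_1M^{\theta p-1}<1$.
\end{proof}

\subsection{Factors of superpolynomial growth}

The difficulty is now that F\o lner sets may have thin tentacles, which would create too many long edges. Say that a finite set $A$ is \emph{fat} if, for every non-empty $B\subset A$ with $|B|\leq|A|/2$, the number $e(B,A\setminus B)$ of edges between $B$ and $A\setminus B$ satisfies
\[e(B,A\setminus B)\geq\frac{|\delta B|}{6(2+\log_2|B|)^2}.\]

\begin{lemma}\label{lem:fat}
Every finite set $A$ has a partition into fat sets $A_i$ with $\sum_i|\delta A_i|\leq\frac32|\delta A|$.
\end{lemma}

\begin{proof}
Let $w(m)=\frac32-\frac1{2(1+\log_2m)}$, which increases from $1$ to $\frac32$. Choose a partition minimizing $\sum_i|\delta A_i|\,w(|A_i|)$. Comparison with the trivial partition gives the bound.

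Let $B\subset A_i$ with $|B|\leq|A_i|/2$, and put $e=e(B,A_i\setminus B)$. Then $|\delta(A_i\setminus B)|=|\delta A_i|-|\delta B|+2e$. Since splitting off $B$ does not decrease the sum, we get $3e\geq|\delta B|\,(w(2|B|)-w(|B|))$, as required.
\end{proof}

Fat sets are connected. Assume that $P$ has superpolynomial growth, and fix $Q>1$. By (I2), fat sets satisfy $e(B,A\setminus B)\geq c|B|^{1-1/Q}$. Applying this to the sets $B=A\cap B(x,r)$ with $x\in A$, and summing over $r$, gives
\[|A\cap B(x,r)|>\min\{|A|/2,\ cr^Q\}.\]
Hence $\diam A\leq C|A|^{1/Q}$. For $1\leq r\leq\diam A$, it follows that
\begin{equation}\label{eq:packing}
\text{an $r$-separated subset of $A$ has at most $C|A|r^{-Q}$ points.}
\end{equation}

\begin{proposition}\label{prop:super}
If $P$ has superpolynomial growth and satisfies $(\mathrm F_p)$, with $p\geq1$, then $P$ has a $(p,q)$-canopy for every finite $q\geq1$.
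\end{proposition}

\begin{proof}
Put $m_k=2^{2^k}$ and $\varepsilon_k=1/j(m_k)$. By (I3), $\sum_k2^{kp}\varepsilon_k<\infty$. The \emph{perimeter} of a random partition is $\sum_s\PP(1\not\sim s)$.

\medskip\noindent\textbf{First step: nested partitions.}
Choose $F$ with $|F|\leq m_k$ and $|\delta F|=\varepsilon_k|F|$. Give independent uniform labels to the elements $g\in P$, and assign each point to the translate $gF$ of smallest label that contains it. This yields a partition $\mathcal Q_k$ with classes of size at most $m_k$ and perimeter at most $2\varepsilon_k$.

Fix $n$. Obtain $\Pi_n$ by applying Lemma \ref{lem:fat} to the classes of $\mathcal Q_n$. For $k=n-1,\dots,1$, obtain $\Pi_k$ by applying it to the common refinement of $\Pi_{k+1}$ and $\mathcal Q_k$. Take a weak limit as $n\to\infty$, and let $\Pi_0$ be the partition into singletons.

We get nested partitions $\Pi_k$ into fat sets of size at most $m_k$. For $k\geq1$ their perimeters satisfy $\beta_k\leq3\sum_{i\geq k}(3/2)^{i-k}\varepsilon_i$. Since $2^p>3/2$,
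\begin{equation}\label{eq:beta}
\sum_k2^{kp}\beta_k<\infty .
\end{equation}

\medskip\noindent\textbf{Second step: the tree.}
By induction on $k$, we build a rooted binary tree for each class $A\in\Pi_k$ that contains a port. Its leaves are the ports of $A$, and its vertices are located in $A$. For $k=0$ it is a single vertex.

For $k\geq1$, let $n_A$ be the number of classes of $\Pi_{k-1}$ in $A$ that contain a port. Put $A_0=A$. Let $A_i$ be a maximal $2^i$-separated subset of $A_{i-1}$, and map $A_{i-1}$ to $A_i$ by a nearest point map. The fibers of the composite $A\to A_i$ have diameter at most $2^{i+2}$, and they are nested as $i$ varies. Order $A$ so that all these fibers are intervals.

List the $n_A$ roots already built in the order of their locations. Join them by a balanced binary tree, which has depth at most $2^k$. Each new vertex corresponds to an interval of the list, and we locate it at the first member of that interval.

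Let $T_P$ be the union of these trees. Two ports in the same class of $\Pi_k$ are at distance at most $2^{k+2}$ in $T_P$. Two given points lie in different classes with probability $O(\beta_k)$. So $T_P$ is a one-ended tree, and (3) follows from (\ref{eq:beta}). Condition (1) is clear.

\medskip\noindent\textbf{Last step: lengths of the edges.}
The edges from a new vertex to its children are no longer than the diameter of its interval. An interval of diameter larger than $2^{i+2}$ contains two consecutive members in different fibers of $A\to A_i$. At each depth the intervals are disjoint, so at most $|A_i|$ of them have this property.

Take $Q=8q$ in (\ref{eq:packing}). The number of new vertices whose interval has diameter larger than $2^{i+2}$ is at most
\[\min\{n_A,\ C2^k|A|2^{-8qi}\}\leq Cn_A^{3/4}(2^k|A|)^{1/4}2^{-2qi}.\]
So the new edges contribute at most $Cn_A^{3/4}(2^k|A|)^{1/4}$ to the sum in (2).

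Every class has a boundary edge, so the classes of $\Pi_{k-1}$ have density at most $\beta_{k-1}$. By H\"older's inequality, step $k$ contributes at most $C2^{k/4}\beta_{k-1}^{3/4}$ to the density. This is summable, since $\beta_k=O(2^{-k})$.
\end{proof}

\section{Accessibility}\label{sec:access}

\begin{proposition}\label{prop:access}
A group with a tree model of type $(1,1)$ is accessible.
\end{proposition}

For a function $f$ on $\Lambda$, put $\nabla f(g,s)=f(gs)-f(g)$. Let $\D\subset\ell^2(\Lambda\times S)$ be the closed span of the vectors $\nabla\mathbf 1_A$, where $A$ ranges over the cuts. For $N\geq|S|$, let $\D_N$ be the closed span of those with $|\delta A|\leq N$. It contains the gradients of all finitely supported functions. Let $\Delta_N$ be the von Neumann dimension of $\D\ominus\D_N$ over $\Lambda$. The proposition follows at once from the next two lemmas.

\begin{lemma}
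If $\Lambda$ has a tree model of type $(1,1)$, then $N\Delta_N\to0$.
\end{lemma}

\begin{proof}
Let $A$ be a cut. Join the locations of the endpoints of each edge of $T$ by a geodesic. Since $\langle\ell\rangle<\infty$, mass transport shows that each Cayley edge lies on finitely many of these geodesics. So $\pi^{-1}A$ has finite boundary in $T$. Hence the indicator of $A'=\iota^{-1}\pi^{-1}A$ is a finite linear combination of a constant and of indicators of cuts $\iota^{-1}H$.

We claim that $A\triangle A'$ is almost surely finite. There are countably many cuts, so otherwise it would equal a fixed infinite set $B$ with positive probability. On that event, $d(g,\pi\iota g)\to\infty$ as $g\to\infty$ in $B$, because $g$ and $\pi\iota g$ lie on different sides of $\delta A$. This is impossible, since these variables are finite and all have the same law.

Thus $\D$ is almost surely spanned by $\D_N$ together with the gradients of the cuts $\iota^{-1}H$ of size $|\delta(\iota^{-1}H)|>N$. Now compute dimensions over the crossed product of the probability space by $\Lambda$ (see \cite{Gab02}). A constant field has its usual dimension, and a family of vectors indexed by a set of density $\rho$ spans a field of dimension at most $\rho$. Therefore
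\[\Delta_N\leq\langle\mathbf 1_{|\delta(\iota^{-1}H)|>N}\rangle ,\]
and the right-hand side is $o(1/N)$ by (\ref{eq:capacity}).
\end{proof}

Call a subgroup \emph{$N$-elliptic} if every cut with $|\delta A|\leq N$ meets it in a finite or cofinite subset. We use the structure trees of Dicks and Dunwoody \cite[Theorem II.2.20]{DD}, \cite{TW}. For each $N$ there are a $\Lambda$-tree $\Sc_N$ without inversions and an equivariant map $\Lambda\to\Sc_N$ with the following property: the preimages of the half-trees are cuts of size at most $N$, and they generate the same Boolean ring as all cuts of size at most $N$.

The stabilizer of a cut $A$ acts freely on $\delta A$, so edge stabilizers in $\Sc_N$ have order at most $N$. A subgroup fixing a vertex is $N$-elliptic, while a subgroup containing a hyperbolic element is not. So a finitely generated subgroup is $N$-elliptic if and only if it fixes a vertex of $\Sc_N$.

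\begin{lemma}
If $\Lambda$ is inaccessible, then $\Delta_N\geq\frac1{6(N+1)}$ for infinitely many $N$.
\end{lemma}

\begin{proof}
Fix $N_0\geq|S|$. The vertex groups of a minimal subtree $\Sc$ of $\Sc_{N_0}$ are finitely generated, and one of them, say $Q$, is inaccessible. In particular $Q$ has infinitely many ends and is non-amenable.

Any splitting of $Q$ over a finite group can be used to blow up the corresponding vertices of $\Sc$. Hence some cut of $\Lambda$ divides $Q$ into two infinite parts. Let $N\geq N_0$ be the largest integer such that $Q$ is $N$-elliptic. Then $Q$ fixes no vertex of $\Sc_{N+1}$, so it has a non-trivial one-edge splitting over a group $K$ with $|K|\leq N+1$. Let $Q_i$ be the vertex groups of this splitting (there are one or two). Since $Q$ is not two-ended,
\[\frac1{|K|}-\sum_i\frac1{|Q_i|}\geq\frac1{6|K|}.\]

Blow up $\Sc$ along this splitting. Let $e$ be the new edge, with endpoints $v_0$ and $v_1$. Extend a cochain $c\in\ell^2(\Lambda e)$ by zero to the other edges, let $u$ be a primitive of $c$, and put $f(g)=u(gv_0)$. Then $\Phi(c)=\nabla f$ defines a bounded equivariant map from $\ell^2(\Lambda e)$ to $\D$.

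Suppose that $\Phi(c)\in\D_N$. As $Q$ is $N$-elliptic, on each coset $gQ$ the $Q$-gradient of $f$ is a limit of gradients of finitely supported functions. By non-amenability, $f|_{gQ}$ is then a constant plus an $\ell^2$ function, whose norm is at most a fixed multiple of the norm of that gradient.

The cosets $gQ$ correspond to the disjoint copies of the Bass--Serre tree of $Q$ in the blow-up. Subtract the constant from $u$ on each copy. We get a primitive $u'$ of $c$ on these copies such that $g\mapsto u'(gv_0)$ is in $\ell^2(\Lambda)$. The same then holds for $g\mapsto u'(gv_1)$. These functions are right invariant under the vertex stabilizers. So $\Phi^{-1}(\D_N)$ has dimension at most $\sum_i1/|Q_i|$, where $1/\infty=0$. Since $\ell^2(\Lambda e)$ has dimension $1/|K|$, we conclude that $\Delta_N\geq1/(6|K|)$.
\end{proof}

\section{Constraints on the one-ended factors}\label{sec:constraints}

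In this section $(T,\iota,\pi)$ is a $4$-regular model of type $(1,1)$, and $P\leq\Lambda$ is a finitely generated one-ended subgroup. The notations $j$, $V$, $B(g,r)$ and $s$ refer to $P$ and its generators. These generators are words in those of $\Lambda$, so the variables $D_s$ have the same integrability as before.

\subsection{Cutting the tree}

\begin{lemma}\label{lem:marks}
For each $m\geq1$ there is a $P$-equivariant random set of vertices $\C_m\subset T$ with the following properties.
\begin{enumerate}
\item Each component of $T\setminus\C_m$ contains $\iota(g)$ for fewer than $m$ elements $g\in P$.
\item If $W(v)\subset P$, for $v\in\C_m$, are equivariantly chosen sets of size at most $w$, then $\PP\big(1\in\bigcup_v W(v)\big)\leq w/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage in $P$ of a half-tree is a cut of $P$, hence is finite or cofinite. Orient each edge of $T$ towards the cofinite side. The fibers of $\iota$ are finite, so each vertex has exactly one outgoing edge. Only finitely many points of $P$ are mapped at or below a given vertex.

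Let each $g\in P$ send a token upwards from $\iota(g)$. A vertex that receives at least $m$ tokens in total, counting its own, keeps them and is put in $\C_m$. Otherwise it passes them to its parent. This is well defined by induction from below.

Finitely many vertices of a component of $T\setminus\C_m$ have a common ancestor in that component, which gives (1). For (2), if the token of $g$ is kept by $v$, let $g$ send mass $1/m$ to each point of $W(v)$. Every $g$ sends at most $w/m$, and every point of the union receives at least $1$.
\end{proof}

We write $g\sim_m g'$ if $g=g'$, or if $\iota g$ and $\iota g'$ lie in the same component of $T\setminus\C_m$. This is a partition of $P$ into sets of size at most $m$.

\begin{proposition}\label{prop:F1}
The group $P$ satisfies $(\mathrm F_1)$.
\end{proposition}

\begin{proof}
Let $k$ range over the powers of $2$, and put
\[R(v)=\sup_k\max\{0,\ k-d_T(v,\C_{10^k})\}.\]
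Balls of radius $k$ in $T$ have at most $5^k$ vertices. By Lemma \ref{lem:marks}(2),
\begin{equation}\label{eq:near}
\PP\big(d_T(\iota1,\C_{10^k})\leq k\ \text{ and }\ |P\cap\iota^{-1}(\iota 1)|\leq N\big)\leq N2^{-k}.
\end{equation}
By Borel--Cantelli, $R$ is finite. It is $1$-Lipschitz on $T$.

The function $F_k=\min\{k/2,\max\{0,k-R\}\}$ vanishes on $\C_{10^k}$. It varies only where $R\in[k/2,k]$, so $\sum_k|F_k(u)-F_k(v)|\leq1$ for every edge $(u,v)$.

Apply Lemma \ref{lem:iso} to $F_k\circ\iota$ and $\sim_{10^k}$. The quantity $\partial_s$ is at most the total variation of $F_k$ along the geodesic from $\iota1$ to $\iota s$. Summing over $k$ gives
\[\sum_k\frac{\E F_k(\iota1)}{j(10^k)}\leq\sum_s\E D_s<\infty.\]
Since $\E F_k(\iota1)\geq k/4$ for large $k$, the result follows from (I3).
\end{proof}

\subsection{Aligning the fundamental domains}

Assume from now on that $\Lambda$ is accessible with infinitely many ends, and that $P$ is a one-ended factor. Take the graph $\G$ of \S\ref{sec:spaces} with $\Lambda_1=P$, independent of the model. For $v\in T$, let $\varrho(v)$ be the point of the piece $P$ closest to $\pi(v)$ in $\G$.

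A priori $\pi\circ\iota$ may be very far from the identity. Non-amenability allows us to correct this.

\begin{proposition}\label{prop:align}
Suppose that $D_s\in L^p$ for all generators of $\Lambda$, and let $1\leq p'<p$. There is an equivariant map $\iota^*\colon\Lambda\to T$ such that $d_T(\iota1,\iota^*1)\in L^{p'}$ and $d(g,\varrho(\iota^*g))\leq C_0$ for all $g\in P$.
\end{proposition}

\begin{proof}
For each $g\in\Lambda$, choose a bridge $b(g)$ attached to the piece of $g$ within distance $C_0$ of $g$. Let $K$ be the set of edges of $T$ whose endpoints are located on opposite sides of $b=b(1)$. An edge of $T$ crosses at most $C\ell$ bridges in this way, so $\E|K|<\infty$ by mass transport.

Put $k=d_T(\iota1,K)$. It suffices to show that $k\in L^{p'}$. Indeed, we then let $\iota^*(1)$ be the endpoint, on the side of $b$ away from $P$, of a nearest edge of $K$. Its image under $\varrho$ is the port of $b$.

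\medskip\noindent\textbf{First step: a harmonic replacement.}
Let $a>1$ be given by $1/p'=1/p+a-1$. Consider equivariant fields $F$ that assign to each $g\in\Lambda$ a vector $F(g)$ indexed by the half-trees of $T$. For $a\leq r\leq\infty$, give them the norm $\big\|\,\|F(1)\|_{\ell^a}\big\|_{L^r}$. Let $\mathsf M$ be the operator that averages $F$ over the neighbours of $g$ in $\Lambda$.

For $r=\infty$, the operator $\mathsf M$ has norm at most $1$. For $r=a$, mass transport shows that the $a$-th power of the norm of $F$ is $\langle\sum_g|F(g)_H|^a\rangle$. In this case the norm of $\mathsf M$ is at most that of the Markov operator on $\ell^a(\Lambda)$, which is less than $1$ by non-amenability. By Riesz--Thorin interpolation, $\mathsf M$ has norm less than $1$ for $r=ap$.

Put $u(g)_H=\mathbf 1_{\iota g\in H}$. Then $\|u(g)-u(g')\|_{\ell^a}^a=2d_T(\iota g,\iota g')$, so $\mathsf Mu-u$ has finite norm for $r=ap$. Hence the series $\sum_n\mathsf M^n(\mathsf Mu-u)$ converges absolutely. Let $w_n$ be the simple random walk on $\Lambda$ from $1$, and let $\PP_w$ be its law. We have shown that the limits $h_H=\lim_n\PP_w(\iota w_n\in H)$ exist almost surely, and that
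\[Y=\sum_H|h_H-u(1)_H|^a\in L^p.\]

\medskip\noindent\textbf{Second step: the walk sees both sides.}
The Green function of $\Lambda$ tends to zero at infinity. So the walk eventually stays on any given side of $b$ with probability at least some deterministic $c>0$.

The law of $d(w_n,\pi\iota w_n)$ does not depend on $n$, while $w_n\to\infty$. Therefore the probability that $w_n$ and $\pi\iota w_n$ lie on opposite sides of $b$ tends to zero. Along a subsequence, this also holds for almost every sample of the model. Let $\Sigma$ be the side not containing $\pi\iota(1)$. Then, almost surely,
\[\limsup_n\PP_w(\pi\iota w_n\in\Sigma)\geq c.\]
In particular $K$ is non-empty.

\medskip\noindent\textbf{Last step.}
For $1\leq i\leq k$, let $\mathcal H_i$ be the set of half-trees that do not contain $\iota1$ and are bounded by the $i$-th edge of a geodesic from $\iota1$ to an edge of $K$. There are at most $|K|$ of them, and they cover $\pi^{-1}\Sigma$. So $\sum_{H\in\mathcal H_i}h_H\geq c$, and H\"older's inequality gives $\sum_{H\in\mathcal H_i}h_H^a\geq c^a|K|^{1-a}$.

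Summing over $i$, we get $k\leq c^{-a}\,Y\,|K|^{a-1}$. This is in $L^{p'}$ by H\"older's inequality again.
\end{proof}

\subsection{Higher moments}

Suppose that the model has type $(p,q)$ with $p>1$, and fix $1\leq p'<p$. We replace $\iota$ by $\iota^*$. The new model has type $(p',q)$, and the fibers of $\iota$ on $P$ have bounded size.

\begin{proposition}\label{prop:Fp}
We have $\log\Fol(n)=O(n^{1/p'})$.
\end{proposition}

\begin{proof}
If $1\not\sim_{10^k}s$, then $D_s>k$ or $d_T(\iota1,\C_{10^k})\leq k$. By (\ref{eq:near}), this has probability $O(k^{-p'})$. Lemma \ref{lem:iso} with $f=1$ gives $j(10^k)\geq ck^{p'}$.
\end{proof}

We now bring in the second cocycle. Let $r\geq C_0$ and $n\geq1$. Call $y\in P$ \emph{fast} if some geodesic of $T$ with at most $n$ edges starts in $\varrho^{-1}B(y,2r)$ and leaves $\varrho^{-1}B(y,3r)$. Let $\eta$ be the probability that a given point is fast.

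\begin{lemma}\label{lem:main}
Put $\phi=\eta+V(3r)/m$. Then
\[r(1-\phi)\leq Cj(m)\big(\phi+rn^{-p'}\big),\qquad\text{and}\qquad \eta\leq CV(3r)\,n^{q-1}r^{-q}.\]
If $\ell$ has an exponential moment, then also $\eta\leq CV(3r)e^{-cr/n}$.
\end{lemma}

\begin{proof}
Call $y$ \emph{good} if it is not fast and $B(y,3r)$ does not meet $\varrho(\C_m)$. By Lemma \ref{lem:marks}(2), a point is good with probability at least $1-\phi$. Put
\[f(g)=\max\{0,\ r-d(g,\{\text{good points}\})\}.\]
Suppose that $f(1)>0$ and $D_s\leq n$. There is a good point $y$ within distance $r$ of $1$. The geodesic from $\iota1$ to $\iota s$ starts in $\varrho^{-1}B(y,2r)$, so it stays in $\varrho^{-1}B(y,3r)$ and avoids $\C_m$. Hence $1\sim_ms$.

It follows that $\partial_s\leq r$ always, that $\partial_s\leq1$ if $D_s\leq n$, and that $\partial_s=0$ if moreover $s$ is good. Lemma \ref{lem:iso} gives the first inequality.

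A geodesic of $\G$ crosses each piece between the projections of its endpoints to that piece. So for an edge $(u,v)$ of $T$, the distances between the projections of $\pi u$ and $\pi v$ to the various pieces add up to at most $C\ell(u,v)$. By mass transport,
\[\E\sum_{(u,v):\ \varrho u=1}d(\varrho u,\varrho v)^q\leq C\langle\ell^q\rangle.\]
If $y$ is fast, then at most $n$ edges starting in $\varrho^{-1}B(y,3r)$ have projected lengths adding up to at least $r$. The sum of the $q$-th powers of these lengths is at least $r^qn^{1-q}$. Markov's inequality gives the second bound.

One of these edges has projected length at least $r/n$. By the same mass transport, the expected number of such edges with $\varrho u=1$ is at most $C\langle\ell\,\mathbf 1_{C\ell\geq r/n}\rangle$. This gives the last bound.
\end{proof}

\begin{proposition}\label{prop:threshold}
If $P$ has polynomial growth of degree $d$, then $(p-1)(q-d)\leq d-1$.
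\end{proposition}

\begin{proof}
Otherwise we can choose $p'<p$ with $d-q+(q-1)/p'<0$. Fix a large integer $L$, put $m=Lr^d$ and $n=(Lr)^{1/p'}$, and let the integer $r$ tend to infinity. Then $\eta\to0$, so $\phi\leq C/L+o(1)$. By (I1), $j(m)\leq CL^{1/d}r$. Lemma \ref{lem:main} gives, in the limit,
\[1-C/L\leq CL^{1/d-1},\]
with $C$ independent of $L$. Since $d\geq2$, this is false for large $L$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:L1}]
Clearly (2) implies (1). Assume (1). By Propositions \ref{prop:dictionary}, \ref{prop:access} and \ref{prop:F1}, the group $\Lambda$ is accessible and its finitely generated one-ended subgroups satisfy $(\mathrm F_1)$. In particular these subgroups are amenable. As $\Lambda$ is ME to $F_2$, it is non-amenable, so it has infinitely many ends. This is (3).

Assume (3). By (I2) and Propositions \ref{prop:poly} and \ref{prop:super}, each one-ended factor has a $(1,q)$-canopy for every finite $q\geq1$. Proposition \ref{prop:assembly} gives (2).
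\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
The first item follows from Propositions \ref{prop:assembly}, \ref{prop:poly} and \ref{prop:super}. The second follows from Proposition \ref{prop:F1} when $p=1$, and from Propositions \ref{prop:Fp} and \ref{prop:threshold} when $p>1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exponent}]
Take $q=p$ in Theorem \ref{thm:Lp}. In the polynomial case, $p(P)$ is the larger root of $(p-1)(p-d)=d-1$, and the other root is less than $1$. In the superpolynomial case, $p(P)$ is the supremum of the $p$ for which $(\mathrm F_p)$ holds, because $\Fol$ is non-decreasing.
\end{proof}

\section{Application to rigidity}\label{sec:gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
An accessible group without one-ended factors is virtually free. By Theorem \ref{thm:L1}, proving that $\Lambda$ is virtually free therefore amounts to excluding a one-ended factor $P$.

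(1) The coupling is $(L^p,L^q)$ for all $q$, so $P$ has superpolynomial growth by Proposition \ref{prop:threshold}. Fix $4<p'<p$. Proposition \ref{prop:Fp} and (I1) give $\log V(r)=O(r^{1/4})$.

There are arbitrarily large $r$ with $V(r^2)\geq r^3V(3r)$. Otherwise we would have $V(t)\leq t^{3/2}V(t^{2/3})$ for all large $t$, and iterating would give polynomial growth. For such $r$, take $m=\lfloor V(r^2)/2\rfloor$ and $n=r^{1/2}$ in Lemma \ref{lem:main}. Then $\phi=O(r^{-3})$, and $j(m)=O(r^2)$ by (I1). We get
\[1-\phi=O(r^{-2}+r^{2-p'/2}),\]
which is impossible for large $r$.

(2) Assume (b), and let $\Lambda$ be $L^p$ ME to $F_2$ for all finite $p$. A one-ended factor would have $p(P)=\infty$. It would then have superpolynomial growth and satisfy $\log\Fol(n)\leq n^{o(1)}$. By (I1) we would get $\log V(r)\leq r^{o(1)}$, contradicting (b).

Conversely, let $P$ have superpolynomial growth with $\log V(r)\leq r^{o(1)}$. Then $P$ is one-ended. Some ball $B$ of radius at most $r$ satisfies $|\delta B|/|B|\leq C(\log V(r))/r$. So $\log\Fol(n)\leq n^{o(1)}$, and $P$ satisfies $(\mathrm F_p)$ for every $p$. By Theorem \ref{thm:Lp}, the group $P*\Z$ is $L^p$ ME to $F_2$ for all finite $p$, and it is not virtually free.
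\end{proof}

\end{document}
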